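\documentclass[letterpaper,10pt]{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathcal H}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\MW}{\operatorname{MW}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{Higher Siegel--Veech constants, heights, and non-varying strata of differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

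\begin{document}
\maketitle

\begin{abstract}
The Eskin--Kontsevich--Zorich formula identifies the area Siegel--Veech constant of a Teichm\"uller curve, up to an explicit term, with the normalized degree of the Hodge bundle. We show that higher moments of the cylinder areas are governed by heights. In every stratum of Abelian differentials we express the third moment through a N\'eron--Tate height and an energy term at the cusps. This gives a sharp upper bound, and we prove that the third moment is non-varying exactly on the hyperelliptic components. In the minimal strata the first three moments determine the heights of three components of the Ceresa cycle. We also obtain new non-varying constants for $\HH(4)^{\rm odd}$ and for all strata of quadratic differentials in genus zero.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A component of a stratum of differentials is called non-varying if its Teichm\"uller curves all have the same sum of Lyapunov exponents. Hyperelliptic components and strata of genus zero have this property \cite{EKZ}, and so do a number of strata of low genus \cite{Ba, CM1, CM2}. Yu--Zuo \cite{YZ1} and Chen--Yu \cite{CY} traced these cases back to the Harder--Narasimhan filtration of the Hodge bundle. For Abelian differentials, Chen \cite{Ch} has recently shown that there are no further examples.

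By \cite{EKZ}, these results on the sum are statements about the number of flat cylinders weighted by area. This count is the first of a sequence $c_{{\rm area}^p}$, in which each cylinder is weighted by the $p$-th power of its area. We write
$$s_p=\frac{\pi^2}{3}\,c_{{\rm area}^p}.$$
For the Masur--Veech measure on a stratum of Abelian differentials, all $s_p$ are determined by $s_1$ \cite{Vo, BG}. That computation integrates over the whole stratum and does not apply to a closed orbit. In this paper we give an algebro-geometric meaning to higher constants of Teichm\"uller curves, and we solve the non-varying problem for $s_3$.

Let $C$ be a Teichm\"uller curve with hyperbolic area $2\pi\chi$. In Section~\ref{sec:area} we show that the flat area form defines a real divisor class of degree one on the generic fiber. Subtracting the normalized log canonical class gives an element $\mathbf b$ of the Mordell--Weil group tensored with $\RR$. We denote its N\'eron--Tate height by $\hat h(\mathbf b)\geq 0$. The same comparison at a cusp $c$ gives a number $\mathcal E_c\geq0$, defined in \eqref{eq:energy} from the cylinder decomposition.

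If the differential has a single zero, we also consider the Ceresa cycle based at that zero. Its class has three components, according to the number $i=0,1,2$ of factors lying in the tautological plane. Their normalized heights $h_i\geq0$ are defined in \eqref{eq:hi}.

\begin{theorem}\label{main}
Let $\HH$ be a connected component of $\HH(m_1,\ldots,m_n)$ in genus $g\geq2$, and set $e=2g-2+n$.
\begin{itemize}
\item[(1)] Every Teichm\"uller curve $C$ in $\HH$ satisfies
$$s_3(C)=\frac1e-\frac2\chi\Big(\hat h(\mathbf b)+\sum_c\mathcal E_c\Big).$$
In particular $s_3(C)\leq 1/e$. This bound is attained in every $\HH$.
\item[(2)] The constant $s_3$ is the same for all Teichm\"uller curves in $\HH$ if and only if $\HH$ is hyperelliptic. In that case every $\SL_2(\RR)$-invariant probability measure on $\HH$ has
$$s_1=\frac{(e+1)(e+2)}{6e},\qquad s_2=\frac{e+2}{3e},\qquad s_3=\frac1e.$$
\item[(3)] If $n=1$ and $g\geq3$, then every Teichm\"uller curve in $\HH$ satisfies
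$$s_1=\frac{g(2g+1)}{3(2g-1)}-h_0-h_1-h_2,\qquad
s_2=\frac{2g+1}{3(2g-1)}-\frac{h_1+2h_2}{3},\qquad
s_3=\frac1{2g-1}-h_2.$$
\end{itemize}
\end{theorem}

The two formulas for $s_1$ are known and are listed for comparison. The one in (2) is in \cite{EKZ}. The one in (3) is the formula for the total height of the Ceresa cycle \cite{HR, Zh}.

The bound in (1) also holds for quadratic differentials (Corollary~\ref{cor:quad}). The values in (2) come from identities that hold for every invariant measure on every stratum of genus zero (Theorem~\ref{thm:zero}). Part (3) produces a non-varying constant outside the hyperelliptic setting.

\begin{corollary}\label{cor:four}
Every Teichm\"uller curve in $\HH(4)^{\rm odd}$ has $s_2=2/5$ and $1/10\leq s_3\leq1/5$.
\end{corollary}

For square-tiled surfaces these results have an elementary form. Fix an $\SL_2(\mathbb Z)$-orbit of surfaces with $N$ squares, and let $w$ and $h$ run over the circumferences and heights of the horizontal cylinders. The mean of $\sum h^3w$ over the orbit is at most $N^2/e$, with equality in the hyperelliptic components. The mean of $\sum h^2$ equals $5N/9$ in $\HH(2)$, equals $N/2$ in $\HH(1,1)$, and equals $2N/5$ in $\HH(4)^{\rm odd}$.

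Conversely, counting cylinders detects sections of the family of Jacobians.

\begin{corollary}\label{cor:mw}
Every algebraically primitive Teichm\"uller curve in $\HH(2g-2)$ has $s_3=1/(2g-1)$. In a non-hyperelliptic component of $\HH(2g-2)$, every Teichm\"uller curve outside a finite union of proper orbit closures has $\hat h(\mathbf b)>0$, and hence has Mordell--Weil group of positive rank.
\end{corollary}

Several of our tools have earlier sources. The form used for (1) is a pullback of a Betti form, and its singularity at a node is the one studied for the universal elliptic curve in \cite{BKK}. In a minimal stratum $\mathbf b$ is a Chow--Heegner point in the sense of \cite{DRS}. Non-varying results in genus zero for cylinders of prescribed configuration were obtained by Pardo \cite{Pa}, who also applied \cite{EKZ} to auxiliary covers. The proof of (3) is based on the relations of Morita \cite{Mor2} and Kawazumi \cite{Ka} for the cup square of the Johnson class. We contract these relations with the tautological projector and compute the terms at the cusps.

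We do not settle the conjecture in \cite{CY} on the strata of quadratic differentials with non-varying $s_1$. It also remains open to extend (3) to several zeros, and to extend the bound in (1) to orbit closures in which Teichm\"uller curves are not dense.

\section{Siegel--Veech constants and Teichm\"uller curves}\label{sec:prelim}

We allow marked regular points and treat them as zeros of order zero. A cylinder $Z$ is maximal, unoriented, and free of singular and marked points. Its circumference is $w_Z$, and $a_Z$ is its area divided by the area of the surface.

Let $\nu$ be an $\SL_2(\RR)$-invariant probability measure on Abelian or quadratic differentials of a fixed area. Let $W$ be a bounded invariant weight on closed regular geodesics. By the Siegel--Veech formula \cite{Ve} there is a constant $s(W)$ such that for all $R>0$,
\begin{equation}\label{eq:sv}
\int\sum_{w_Z\leq R}\int_Z W(\gamma_x)\,dA(x)\,d\nu=\frac3\pi\,s(W)R^2,
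\end{equation}
where $\gamma_x$ is the closed geodesic of $Z$ through $x$. Rescaling all surfaces by a common factor does not change $s(W)$. The weight $W=a_Z^{p-1}$ gives $s_p$.

Let $L$ be the sum of the nonnegative Lyapunov exponents. For Abelian differentials put $k_j=m_j+1$, so that $e=\sum k_j$. The main formula of \cite{EKZ} is
\begin{equation}\label{eq:ekz}
L=\kappa+s_1,\qquad \kappa=\frac1{12}\sum_j\Big(k_j-\frac1{k_j}\Big).
\end{equation}
For quadratic differentials in genus zero, with cone angle $\pi k(x)$ at the point $x$, the same paper gives
\begin{equation}\label{eq:ekz0}
s_1=-\frac1{24}\sum_x\Big(k(x)-\frac4{k(x)}\Big).
\end{equation}
By \cite{EM, AMY} these formulas apply to all ergodic invariant measures. Hence \eqref{eq:ekz0} holds for every invariant probability measure, by ergodic decomposition.

For the Masur--Veech measure on a component $\HH$, Vorobets \cite{Vo} showed that the proportion of cylinders with $a_Z\geq a$ is $(1-a)^{e-1}$. Equivalently,
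\begin{equation}\label{eq:vor}
s_p(\HH)=\frac{p!}{(e+1)(e+2)\cdots(e+p-1)}\,s_1(\HH).
\end{equation}

\begin{lemma}\label{lem:cont}
If ergodic invariant probability measures $\nu_i$ on a stratum of Abelian differentials converge to such a measure $\nu$, then $s_p(\nu_i)\to s_p(\nu)$ for all $p\geq1$.
\end{lemma}

\begin{proof}
The sum $L$ is the integral of a bounded continuous function \cite{Fo}, so the case $p=1$ follows from \eqref{eq:ekz}. A cylinder persists under small deformations, and its area and circumference vary continuously. Thus the nonnegative functions $\sum_{w_Z<1}a_Z^p$ and $\sum_{w_Z<1}(a_Z-a_Z^p)$ are lower semicontinuous. It follows that
$$\liminf s_p(\nu_i)\geq s_p(\nu),\qquad \liminf\,(s_1-s_p)(\nu_i)\geq (s_1-s_p)(\nu).$$
Together with the case $p=1$, this proves the claim.
\end{proof}

We call a sequence of Teichm\"uller curves in $\HH$ generic if every proper orbit closure contains only finitely many of its terms. By \cite[Theorem 2.3]{EMM} a generic sequence equidistributes in $\HH$. There are only countably many orbit closures \cite{EMM}. Therefore any set of Teichm\"uller curves that does not lie in finitely many proper orbit closures contains a generic sequence. This applies in particular to the set of all Teichm\"uller curves in $\HH$.

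Next we recall the standard model of a Teichm\"uller curve \cite{Mo1, CM1}. Let $(X,\omega)$ be a Veech surface of area one. Choose a torsion-free subgroup $\Gamma$ of finite index in the affine group such that $\Gamma$ fixes the marked points, acts faithfully on $\mathbb H$, and has multitwists as generators of its cusp stabilizers. Let $C$ be the completion of $C^\circ=\mathbb H/\Gamma$, and let $2\pi\chi$ be the area of $C^\circ$.

There is a semistable family $f\colon S\to C$ with $S$ smooth. It has disjoint sections $D_j$ and a tautological line bundle $\mathcal L$, which satisfy
\begin{equation}\label{eq:family}
\omega_{S/C}=f^*\mathcal L\otimes\mathcal O_S\Big(\sum m_jD_j\Big),\quad
\deg\mathcal L=\frac\chi2,\quad D_j^2=-\frac{\chi}{2k_j},\quad \deg f_*\omega_{S/C}=\frac\chi2L.
\end{equation}
Each cusp corresponds to a cylinder decomposition. Its monodromy twists $\ell_Z$ times in the cylinder $Z$, for a positive integer $\ell_Z$.

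\begin{lemma}\label{lem:cusp}
Summing over the cylinders of all cusps, we have
$$s_p(C)=\frac1{6\chi}\sum_Z\ell_Z\,a_Z^{p-1}.$$
If $X$ is tiled by $N$ unit squares, then $s_p(C)$ is the mean over its $\SL_2(\mathbb Z)$-orbit of $\sum (h/w)(hw/N)^{p-1}$, where the sum runs over the horizontal cylinders.
\end{lemma}

\begin{proof}
Normalize a cusp so that it is horizontal with generator $\tau\mapsto\tau+1$. Then $Z$ has height $\ell_Zw_Z$, so $a_Z=\ell_Zw_Z^2$. On the surface of area one over $\tau$, its circumference is $w_Z/\sqrt{\im\tau}$. This is at most $R$ on a part of the strip $0\leq\re\tau<1$ of hyperbolic area $R^2/w_Z^2$. After unfolding, the left side of \eqref{eq:sv} becomes
$$\frac{1}{2\pi\chi}\sum_Z a_Z^p\,\frac{R^2}{w_Z^2}=\frac{R^2}{2\pi\chi}\sum_Z\ell_Za_Z^{p-1}.$$
The second claim follows from the same unfolding over the modular curve, whose area is $\pi/3$.
\end{proof}

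Let $H=H_1(X,\RR)$ with intersection form $\langle\,,\rangle$. Let $P$ be the symplectic projector onto the tautological plane, so that
\begin{equation}\label{eq:P}
\langle Px,y\rangle=\re\omega(x)\im\omega(y)-\im\omega(x)\re\omega(y).
\end{equation}
By \cite{Mo1} a factor of the family of Jacobians has real multiplication by the trace field, and the tautological plane is one of its eigenspaces. Thus $P$ is a real linear combination of self-adjoint endomorphisms of the family of Jacobians.

\section{The area class and its self-intersection}\label{sec:area}

In this section we prove Theorem~\ref{main} (1). Write $\omega=dx+i\,dy$. The fiber over $\tau\in\mathbb H$ has flat coordinate $z=x+\tau y$. Affine maps preserve $dx\wedge dy$, so this form descends to a closed form $\Theta$ on $S^\circ=f^{-1}(C^\circ)$. With $dd^c=\frac{i}{2\pi}\partial\bar\partial$ we have
\begin{equation}\label{eq:Theta}
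\Theta=2\pi\,dd^c\,\frac{(\im z)^2}{\im\tau}.
\end{equation}
Near $D_j$ we can take $z$ to be a holomorphic function vanishing on $D_j$. Hence $\Theta$ is a smooth real $(1,1)$-form with
$$\Theta\wedge\Theta=0,\qquad \Theta|_{D_j}=0.$$
It is singular at the nodes, and we show that this singularity records $s_3$.

Let $F$ be the class of a fiber. The dual graph of the stable pointed fiber over a cusp has one edge for each cylinder. Its vertices $v$ are the connected components of the union of the horizontal saddle connections. Let $F_v\subset S$ be the component corresponding to $v$. Let $A_v$ be the total area of the half-cylinders adjacent to $v$.

\begin{proposition}\label{prop:theta}
There is a real divisor class $\theta$ on $S$ that restricts to $[\Theta]$ on $S^\circ$ and satisfies
$$\theta\cdot F=1,\qquad \theta\cdot D_j=0,\qquad \theta\cdot F_v=A_v,\qquad \theta^2=\frac1{12}\sum_Z\ell_Za_Z^2.$$
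It has degree zero on all other components of the singular fibers.
\end{proposition}

\begin{proof}
Normalize a cusp as in Lemma~\ref{lem:cusp} and put $t=\exp(2\pi i\tau)$. Consider one of its cylinders, with data $w,\ell$ and $a=\ell w^2$. Measure $z$ from its lower boundary, and set
$$u=\exp(2\pi iz/w),\qquad u'=t^\ell/u,\qquad \xi=-\log|u|^2,\qquad \eta=-\log|u'|^2.$$
The cylinder sweeps out the neck $\{uu'=t^\ell,\ \xi\geq0,\ \eta\geq0\}$. The necks are glued along the saddle connections independently of $t$, and this describes the stable family near the cusp. The surface $S$ is obtained by resolving the points $u=u'=t=0$. Since $\xi$ is pluriharmonic, \eqref{eq:Theta} becomes
$$\Theta=dd^c\,\frac{a\xi^2}{2(\xi+\eta)}=-dd^c\,\frac{a\xi\eta}{2(\xi+\eta)}.$$

Fix a smooth function $\psi$ on $[0,\infty)$ with $\psi(\xi)=\xi$ near $0$ and $\psi(\xi)=0$ for $\xi\geq1$. Take $|t|$ so small that $\xi+\eta>2$ on all necks. On each neck define
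$$\varphi=\frac a2\Big(\psi(\xi)+\psi(\eta)-\frac{\xi\eta}{\xi+\eta}\Big).$$
Near either boundary of the neck, $\varphi=2\pi(\im z)^2/\im\tau$ with $z$ measured from that boundary. These functions therefore glue to a smooth function over a punctured disc. The difference
$$\Theta_0=\Theta-dd^c\varphi=-\frac a2\,dd^c\big(\psi(\xi)+\psi(\eta)\big)$$
is supported in the collars $0<\xi\leq1$ and $0<\eta\leq1$, where it does not depend on $t$. Hence $\Theta_0$ extends smoothly over the singular fiber and vanishes near the nodes. Its integral over one collar in a fiber is $-\frac a2\int_0^\infty\psi''=\frac a2$.

Choose a smooth function $\rho(|t|)$ that is $0$ near the cusp and $1$ near the boundary of the disc. At each cusp replace $\Theta$ by $\Theta_0+dd^c(\rho\varphi)$. The result is a smooth closed real $(1,1)$-form on $S$, and we let $\theta$ be its class. The degrees on the fiber components follow from the description of $\Theta_0$. Moreover $\theta\cdot D_j=0$, since $\Theta$, $\Theta_0$ and $\varphi$ all restrict to zero on $D_j$.

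As $\Theta\wedge\Theta=0$, only the modified necks contribute to $\theta^2$. On one of them our form is $dd^c\Phi(\xi,\eta)$, where
$$\Phi=-\frac a2\big(\psi(\xi)+\psi(\eta)\big)+\rho\varphi.$$
The neck has degree $\ell$ over the $(u,u')$-plane. Its contribution is thus
$$2\ell\int_\Delta\det(\operatorname{Hess}\Phi)\,d\xi\,d\eta,\qquad
\Delta=\{\xi,\eta\geq0,\ r_1\leq\xi+\eta\leq r_2\},$$
where $\rho=1$ near $\xi+\eta=r_1$, and $\rho=0$ near and beyond $\xi+\eta=r_2$.

By Green's theorem the integral is the signed area enclosed by $\nabla\Phi(\partial\Delta)$. We follow $-\frac2a\nabla\Phi$ along the positively oriented boundary of $\Delta$.
\begin{itemize}
\item On $\xi+\eta=r_1$ it traces the arc $((1-r)^2,r^2)$ for $0\leq r\leq1$.
\item On $\eta=0$ it is constant and equal to $(0,1)$.
\item On $\xi+\eta=r_2$ it moves within the coordinate axes from $(0,1)$ to $(1,0)$.
\item On $\xi=0$ it is constant and equal to $(1,0)$.
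\end{itemize}
This loop encloses the region between the arc and the axes once counterclockwise. That region has area $1/6$. The neck therefore contributes $2\ell\cdot\frac{a^2}{4}\cdot\frac16=\frac{\ell a^2}{12}$.

It remains to see that $\theta$ is a real divisor class. The family of Jacobians over $C^\circ$ is a flat bundle of real tori. A flat self-adjoint endomorphism $A$ of $H$ defines a closed form $\Omega_A$ on it by $(x,y)\mapsto\langle Ax,y\rangle$. If $A$ is an endomorphism of the family, then $\pm2\Omega_A$ represents the pullback of the Poincar\'e bundle under $(1,A)$. Hence $[\Omega_P]$ is a real combination of divisor classes. By \eqref{eq:P}, the Abel--Jacobi map based at $D_1$ pulls $\Omega_P$ back to $\Theta$. Since the kernel of $H^2(S,\RR)\to H^2(S^\circ,\RR)$ is spanned by fiber components, the claim follows.
\end{proof}

Consider the divisor
$$D=\frac1e\sum_jk_jD_j.$$
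On the generic fiber it is the log canonical class divided by its degree. Let $\MW$ be the group of rational sections of the family of Jacobians, modulo the constant part. We define $\mathbf b\in\MW\otimes\RR$ to be the class of $\theta-D$.

At a cusp $c$, give each vertex of the dual graph the charge
$$q_v=(\theta-D)\cdot F_v=A_v-\frac1e\sum_{p_j\in v}k_j,$$
where $p_j$ is the $j$-th zero. Thus $q_v$ is the share of the area at $v$ minus its share of the total cone angle. The charges sum to zero, and we set
\begin{equation}\label{eq:energy}
\mathcal E_c=\min\Big\{\sum_Z\ell_ZI_Z^2\ \Big|\ I\text{ is a flow on the dual graph with divergence }q\Big\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main} (1)]
By \eqref{eq:family} we have $D^2=-\chi/(2e)$. Proposition~\ref{prop:theta} and Lemma~\ref{lem:cusp} then give
\begin{equation}\label{eq:square}
(\theta-D)^2=\frac1{12}\sum_Z\ell_Za_Z^2-\frac{\chi}{2e}=\frac\chi2\Big(s_3-\frac1e\Big).
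\end{equation}
Since $(\theta-D)\cdot F=0$, there is a real divisor $V$ supported on the singular fibers such that $\theta-D+V$ is orthogonal to every fiber component. Then
$$(\theta-D)^2=(\theta-D+V)^2+V^2.$$
The number $-(\theta-D+V)^2$ is the N\'eron--Tate height $\hat h(\mathbf b)$, in the normalization of the height pairing in \cite{Sh}. It is nonnegative by the Hodge index theorem.

The intersection matrix of a singular fiber is minus the Laplacian of its dual graph. In that graph $Z$ is subdivided into $\ell_Z$ edges, and the new vertices carry no charge. The coefficients of $V$ are the potential of the charges $q_v$. Hence $-V^2=\sum_c\mathcal E_c$ by Thomson's principle, and the formula follows.

Finally, every component $\HH$ contains a surface with a single horizontal cylinder \cite{KZ}. Each of its $e$ horizontal saddle connections appears once on the top and once on the bottom. We can therefore deform their lengths and the height to $1$ and the twist to $0$. The resulting surface has $e$ squares, and all their vertices are zeros. Thus all horizontal cylinders in its $\SL_2(\mathbb Z)$-orbit have height $1$. Lemma~\ref{lem:cusp} gives $s_3=\sum w/e^2=1/e$.
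\end{proof}

\begin{corollary}\label{cor:quad}
Every Teichm\"uller curve in $\QQ_g(d_1,\ldots,d_n)$ satisfies $s_3\leq1/(2g-2+n)$.
\end{corollary}

\begin{proof}
Pass to the canonical double cover and mark the preimages of all singularities. The above proof of the inequality allows marked points, and the cover has $e=2(2g-2+n)$. Each cylinder lifts to two isometric cylinders, each with half its relative area. By \eqref{eq:sv} the constant $s_3$ of the cover is half that of the base.
\end{proof}

\section{Non-varying and varying strata}

\subsection{Genus zero}

Consider a stratum $\QQ_0(d_1,\ldots,d_n)$ with labeled singularities $p_j$. A closed regular geodesic $\gamma$ cuts the sphere into two discs. Let $t_j(\gamma)$ be the fraction of the area lying in the disc that does not contain $p_j$.

\begin{theorem}\label{thm:zero}
For every $\SL_2(\RR)$-invariant probability measure on $\QQ_0(d_1,\ldots,d_n)$ and every $j$, we have
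$$s(t_j)=\frac1{12}+\frac1{6(d_j+2)},\qquad s(t_j^2)=\frac1{6(d_j+2)}.$$
\end{theorem}

\begin{proof}
Choose a point $y$ uniformly with respect to area. Let $x$ be either $p_j$ or a second independent uniform point. In both cases we obtain an invariant measure on surfaces with two distinguished points. The double cover branched at $x$ and $y$ again has genus zero, so \eqref{eq:ekz0} applies to the resulting measure on covers. Denote its constant by $s_1'$.

The cone angles at $x$ and $y$ are doubled, and all other singularities are duplicated. Therefore
$$s_1'=2s_1-\frac14\Big(\frac1{k(x)}+\frac1{k(y)}\Big).$$
Let $W(\gamma)$ be $1$ if $\gamma$ separates $x$ from $y$ and $0$ otherwise. A geodesic with $W=0$ lifts to two geodesics of the same length. A geodesic with $W=1$ lifts to one geodesic of twice the length. The area swept out doubles in both cases, so \eqref{eq:sv} gives
$$s_1'=2s(1-W)+\tfrac24\,s(W)=2s_1-\tfrac32\,s(W).$$
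Comparing the two expressions, we obtain
$$s(W)=\frac16\Big(\frac1{k(x)}+\frac1{k(y)}\Big).$$

A regular point has $k=2$. If $x=p_j$, then the mean of $W$ over $y$ is $t_j$, which gives the first formula. If both points are random, then the mean of $W$ is $2t_j(1-t_j)$. Hence $s(t_j)-s(t_j^2)=1/12$, which gives the second formula.
\end{proof}

\subsection{Hyperelliptic components}

We now derive the values in Theorem~\ref{main} (2). A surface $X$ in a hyperelliptic component is the canonical double cover of a surface $Y$ in $\QQ_0(e-2,-1^{e+2})$ \cite{KZ}. Let $p_1$ be the zero of $Y$, and let $Z$ be a cylinder on $Y$.

By Gauss--Bonnet, the side of its core curve that does not contain $p_1$ contains exactly two poles. The boundary of $Z$ on that side can only pass through these poles. It is thus a saddle connection joining them, traversed twice, and no area lies beyond it. Consequently $t_1$ is uniformly distributed in $[0,a_Z]$ on $Z$, and
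$$s(t_1)=\tfrac12s_2(Y),\qquad s(t_1^2)=\tfrac13s_3(Y).$$

The two lifts of $Z$ join along the preimage of this saddle connection. They form one cylinder on $X$, with the same circumference and the same relative area as $Z$. Every cylinder on $X$ arises in this way, so $s_p(X)=2s_p(Y)$. Formula \eqref{eq:ekz0} and Theorem~\ref{thm:zero} now give
$$s_1(X)=\frac{(e+1)(e+2)}{6e},\qquad s_2(X)=4\Big(\frac1{12}+\frac1{6e}\Big)=\frac{e+2}{3e},\qquad s_3(X)=\frac1e.$$

\subsection{Non-hyperelliptic components}

\begin{proposition}\label{prop:strict}
If $\HH$ is not hyperelliptic, then its Masur--Veech measure has $s_3(\HH)<1/e$.
\end{proposition}

\begin{proof}
Here $g\geq3$, and the hyperelliptic surfaces form a proper closed subset of $\HH$ \cite{KZ}. Let $C$ be a Teichm\"uller curve whose generic fiber is not hyperelliptic. We bound $L(C)$ using the filtration by vanishing orders from \cite{YZ2} (see also \cite[Section 2.1]{Ch}).

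For $0\leq t<1$ put
$$B_t=\sum_j\lfloor tk_j\rfloor D_j,\qquad V_t=f_*\omega_{S/C}(-B_t).$$
At a jump $t$, the graded quotient embeds in a direct sum of line bundles of degree $t\chi/2$, by \eqref{eq:family}. For $t$ near $1$ we have $V_t=\mathcal L$. Summation by parts gives
$$L(C)\leq\int_0^1\operatorname{rank}V_t\,dt.$$

Let $k=\max k_j$, and let $b_t$ be the degree of $B_t$ on a fiber. Then $\int_0^1b_t\,dt=g-1$. Clifford's theorem gives $\operatorname{rank}V_t\leq g-b_t/2$. For $1/k\leq t<1-1/k$ we have $0<b_t<2g-2$, and then the inequality is strict by at least $1/2$. Hence $L(C)\leq g/2+1/k$. Since $g=(e+2-n)/2$, formula \eqref{eq:ekz} yields
$$s_1(C)\leq\frac e6+\frac12+\Big(\frac1k+\frac1{12}\sum_j\frac1{k_j}-\frac n4\Big).$$
The term in parentheses is negative. Indeed all $k_j\geq2$, while $k\geq5$ if $n=1$ and $k\geq3$ if $n=2$.

Applying Lemma~\ref{lem:cont} to a generic sequence, we obtain $s_1(\HH)\leq(e+3)/6$. By \eqref{eq:vor},
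$$s_3(\HH)\leq\frac{e+3}{(e+1)(e+2)}<\frac1e.\qedhere$$
\end{proof}

By Lemma~\ref{lem:cont}, a non-hyperelliptic component thus contains Teichm\"uller curves with $s_3<1/e$. It also contains one with $s_3=1/e$, by Theorem~\ref{main} (1). This completes the proof of Theorem~\ref{main} (2).

\begin{proof}[Proof of Corollary~\ref{cor:mw}]
With a single zero each dual graph has one vertex, so all $\mathcal E_c$ vanish. For an algebraically primitive curve the Mordell--Weil group is finite, also after unramified base change \cite{Mo2}. Hence $\mathbf b=0$, which proves the first claim.

If the second claim failed, there would be a generic sequence with $\hat h(\mathbf b)=0$, that is, with $s_3=1/e$. This contradicts Lemma~\ref{lem:cont} and Proposition~\ref{prop:strict}.
\end{proof}

\section{The minimal strata and the Ceresa cycle}

Let $C$ be a Teichm\"uller curve in $\HH(2g-2)$ with $g\geq3$, and let $p$ be the zero. We write $H$ also for the local system on $C^\circ$, and extend $\langle\,,\rangle$ to exterior powers by determinants. For a symplectic basis $\alpha_i,\beta_i$ put $\varpi=\sum\alpha_i\wedge\beta_i$.

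Let $2\mathbf c\in H^1(C^\circ,\wedge^3H)$ be the class of the normal function of the Ceresa cycle $X_p-[-1]_*X_p$, where $X_p$ is the Abel--Jacobi image based at $p$. With $T=\operatorname{im}P$ and $M=\ker P$, we have an orthogonal decomposition of polarized real variations of Hodge structure
$$\wedge^3H=\wedge^3M\ \oplus\ (T\otimes\wedge^2M)\ \oplus\ (\wedge^2T\otimes M).$$
Write $\mathbf c=\mathbf c_0+\mathbf c_1+\mathbf c_2$ accordingly.

By \cite{Zu}, the image of compactly supported cohomology in $H^1$ carries a Hodge structure polarized by the cup product, and $\mathbf c$ is a Hodge class in this image. The Hodge--Riemann relations imply that the three numbers $\int_C\langle\mathbf c_i\cup\mathbf c_i\rangle$ are all nonnegative or all nonpositive. We define
\begin{equation}\label{eq:hi}
h_i=\frac2\chi\,\Big|\int_C\langle\mathbf c_i\cup\mathbf c_i\rangle\Big|.
\end{equation}

We next recall the description of $\mathbf c$ in terms of the mapping class group. Let $\Sigma$ be $X$ minus a disc around $p$, with boundary loop $\zeta$. Let $\mathfrak L$ be the completed free Lie algebra on $H$. Let $\mathfrak h_r$ be the space of its derivations of degree $r$ that kill $\varpi\in\mathfrak L_2$. We use the following standard facts.

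\begin{itemize}
\item[(a)] We have $\mathfrak h_1=\wedge^3H$ and $\mathfrak h_2=\operatorname{Sym}^2(\wedge^2H)/\wedge^4H$. Up to a global sign, the bracket is
$$[x_1\wedge x_2\wedge x_3,\ y_1\wedge y_2\wedge y_3]=\sum_{i,j\in\mathbb Z/3}\langle x_i,y_j\rangle\,(x_{i+1}\wedge x_{i+2})\cdot(y_{j+1}\wedge y_{j+2}).$$
If $H'\subset H$ is a symplectic subspace with element $\varpi'$, then $\frac12\varpi'^2$ is, again up to a global sign, the derivation equal to $\operatorname{ad}\varpi'$ on $H'$ and to zero on $H'^\perp$. This is the description by tree diagrams \cite{GL, Ma}.

\item[(b)] A symplectic expansion is an isomorphism from the real Malcev Lie algebra of $\pi_1(\Sigma)$ to $\mathfrak L$ that induces the identity on $H$ and sends $\log\zeta$ to $\varpi$. Such expansions exist and form a torsor under $\exp\mathfrak h_{>0}$ \cite{Ma}. Modulo $\mathfrak h_{\geq3}$, each of them defines a homomorphism
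$$\operatorname{Mod}(\Sigma)\to G=\exp(\mathfrak h_1\oplus\mathfrak h_2)\rtimes\operatorname{Sp}(H).$$
The boundary twist maps to $\exp(\epsilon\varpi^2/2)$, where $\epsilon=\pm1$ depends only on conventions.

\item[(c)] The $\mathfrak h_1$-component of this homomorphism is a cocycle extending the Johnson homomorphism. Its class is $\pm\mathbf c$ \cite{Ha}.

\item[(d)] The first cohomology of $\mathcal M_{g,1}$ with coefficients in $H$ is spanned by the class of the section $(2g-2)p-K_X$ \cite{Mor1}. This section vanishes on $C$. Hence the contraction $\wedge^3H\to H$ kills $\mathbf c$.
\end{itemize}

At a cusp, the core curves $\alpha_Z$ have connected complement, because there is only one zero. They therefore extend to a geometric symplectic basis. Fix one for each cusp, and put $\varpi_Z=\alpha_Z\wedge\beta_Z$.

\begin{lemma}\label{lem:twist}
For each cusp there is a symplectic expansion in which the multitwist maps to
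$$\exp\Big(\frac{\epsilon}{24}\sum_Z\ell_Z\varpi_Z^2\Big)\,U,$$
where $U\in\operatorname{Sp}(H)$ is its action on homology.
\end{lemma}

\begin{proof}
In genus one, $\mathfrak h_1=0$ and $G=\RR\varpi^2\times\SL_2(\RR)$. The twists $T_\alpha$ and $T_\beta$ are conjugate, and $(T_\alpha T_\beta)^6$ is the boundary twist. So the first component of $T_\alpha$ is $\epsilon\varpi^2/24$.

In general, write $\Sigma$ as a boundary connected sum of one-holed tori adapted to the basis, with homology groups $H_i$ and elements $\varpi_i$. Take the free product of symplectic expansions of these tori. In this expansion the multitwist has the stated form. However, $\log\zeta$ maps to $\log(\exp\varpi_1\cdots\exp\varpi_g)$, which agrees with $\varpi$ only up to terms of degree at least four.

These terms are invariant under $\prod\SL(H_i)$. Evaluation of derivations on $\varpi$ gives equivariant surjections $\operatorname{Hom}(H,\mathfrak L_{r+1})\to\mathfrak L_{r+2}$. We can thus remove the extra terms degree by degree, using $\prod\SL(H_i)$-invariant derivations of degree $r\geq2$. The resulting automorphism commutes with $U$. Conjugating by it does not change the multitwist modulo derivations of degree at least three.
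\end{proof}

\begin{proposition}\label{prop:master}
There is a sign $\varepsilon$ such that every monodromy invariant linear form $\Xi$ on $\mathfrak h_2$ satisfies
$$\frac1{12}\sum_Z\ell_Z\,\Xi(\varpi_Z^2)-\frac{\chi}{2(2g-1)}\,\Xi(\varpi^2)=\varepsilon\int_C\Xi[\mathbf c\cup\mathbf c].$$
\end{proposition}

\begin{proof}
Choose $o\in C^\circ$ and trivialize the normal bundle of $D_1$ over $C\setminus\{o\}$. This lifts the monodromy over $B=C^\circ\setminus\{o\}$ to $\operatorname{Mod}(\Sigma)$. The local monodromy at a cusp is the multitwist. At $o$ it is the boundary twist raised to the power $D_1^2=-\chi/(2(2g-1))$.

We obtain a flat $G$-bundle on $B$. A smooth reduction of the structure group to $\operatorname{Sp}(H)$ writes its connection as $\nabla+\sigma_1+\sigma_2$. Here $\nabla$ is the Gauss--Manin connection and $\sigma_r$ is a one-form with values in $\mathfrak h_r$. Flatness means that
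$$\nabla\sigma_1=0,\qquad \nabla\sigma_2+\tfrac12[\sigma_1\wedge\sigma_1]=0.$$

By (b) and Lemma~\ref{lem:twist}, each local monodromy is conjugate to $\exp(y)U$, where $y\in\mathfrak h_2$ is fixed by $U\in\operatorname{Sp}(H)$. Near each puncture we can therefore choose the reduction so that $\sigma_1=0$ and $\sigma_2=-y\,d\arg(t)/2\pi$ in a local coordinate $t$. These choices extend over $B$, because $G/\operatorname{Sp}(H)$ is contractible.

Now $\sigma_1$ has compact support and represents $\pm\mathbf c$ by (c). Since $\Xi$ is flat, $\Xi(\sigma_2)$ is an ordinary one-form, with differential $-\frac12\Xi[\sigma_1\wedge\sigma_1]$. Stokes' theorem gives
$$\sum_{\rm punctures}\Xi(y)=\pm\frac12\int_C\Xi[\mathbf c\cup\mathbf c].$$
Substituting the values of $y$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (3)]
Let $A$ be $P$ or the identity, and let $2r$ be its rank. Let $\partial_A$ be the extension of $A$ to exterior powers as a derivation. Define the contractions
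$$\iota_A(x\wedge y)=\langle Ax,y\rangle,\qquad
\iota_A(x_1\wedge x_2\wedge x_3)=\sum_{i\in\mathbb Z/3}\langle Ax_{i+1},x_{i+2}\rangle\,x_i,$$
and write $\iota=\iota_{\rm id}$. For $\lambda,\mu\in\wedge^2H$ set
\begin{align*}
\Xi_A(\lambda\cdot\mu)&=\tfrac13\big(\iota_A\lambda\cdot\iota\mu+\iota\lambda\cdot\iota_A\mu\big)+\tfrac16\langle\partial_A\lambda,\mu\rangle,\\
\Xi'(\lambda\cdot\mu)&=\iota_P\lambda\cdot\iota_P\mu.
\end{align*}
The subspace $\wedge^4H$ is spanned by the elements
$$(x\wedge y)\cdot(z\wedge w)-(x\wedge z)\cdot(y\wedge w)+(x\wedge w)\cdot(y\wedge z).$$
On such an element, the two terms of $\Xi_A$ give $\frac13$ and $-\frac13$ times $(\iota_A\wedge\iota)(x,y,z,w)$. The form $\Xi'$ gives a Pfaffian, which vanishes because $P$ has rank two. Thus $\Xi_A$ and $\Xi'$ are invariant linear forms on $\mathfrak h_2$.

The curve $\beta_Z$ crosses $\alpha_Z$ once and misses the other core curves. Its vertical period is therefore the height of $Z$, and \eqref{eq:P} gives $\iota_P\varpi_Z=a_Z$. It follows that
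$$\Xi_{\rm id}(\varpi_Z^2)=1,\qquad \Xi_P(\varpi_Z^2)=a_Z,\qquad \Xi'(\varpi_Z^2)=a_Z^2,$$
$$\Xi_A(\varpi^2)=\frac{r(2g+1)}3,\qquad \Xi'(\varpi^2)=1.$$
For $u,v\in\wedge^3H$, the formula in (a) and Laplace expansion of the determinant give
\begin{align*}
\Xi_A[u,v]&=\tfrac13\big(\langle\iota_Au,\iota v\rangle+\langle\iota u,\iota_Av\rangle+\langle\partial_Au,v\rangle\big),\\
\Xi'[u,v]&=\langle\iota_Pu,\iota_Pv\rangle=\langle u_2,v_2\rangle,
\end{align*}
where $u_2,v_2$ are the components in $\wedge^2T\otimes M$.

By (d) we have $\iota\mathbf c=0$. Moreover $\partial_{\rm id}\mathbf c_i=3\mathbf c_i$ and $\partial_P\mathbf c_i=i\,\mathbf c_i$. Multiply the identity of Proposition~\ref{prop:master} by $2/\chi$ and use Lemma~\ref{lem:cusp}. We obtain, with one common sign,
\begin{align*}
s_1-\frac{g(2g+1)}{3(2g-1)}&=\pm(h_0+h_1+h_2),\\
s_2-\frac{2g+1}{3(2g-1)}&=\pm\frac{h_1+2h_2}3,\\
s_3-\frac1{2g-1}&=\pm h_2.
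\end{align*}

To determine the sign we use the slope inequality $(8g+4)\deg f_*\omega_{S/C}\geq g\sum\ell_Z$ of \cite{CH}. By \eqref{eq:ekz}, \eqref{eq:family} and Lemma~\ref{lem:cusp}, it reads $(2g+1)(\kappa+s_1)\geq3gs_1$, where $\kappa=g(g-1)/(3(2g-1))$. So the left side of the first equation is nonpositive. Either the sign is negative or all $h_i$ vanish, and the theorem holds in both cases.
\end{proof}

\begin{remark}
Comparing parts (1) and (3) of Theorem~\ref{main} shows that $h_2=2\hat h(\mathbf b)/\chi$. In $\HH(2g-2)^{\rm hyp}$ the Ceresa cycle based at $p$ vanishes. Part (3) then gives a second proof of the values in (2) for Teichm\"uller curves in that component.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:four}]
Write $\varpi=\varpi_T+\varpi_M$. For $g=3$ the space $M$ has dimension four. Wedging with $\varpi_T$ and with $\varpi_M$ gives isometries from $M$ onto $\wedge^2T\otimes M$ and onto $\wedge^3M$, and $\iota$ is the inverse of each. Since $\iota\mathbf c_1$ has coefficients in $T$, fact (d) implies $\iota\mathbf c_0=-\iota\mathbf c_2$. Hence $h_0=h_2$, and Theorem~\ref{main} (3) becomes
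$$s_1=\frac75-(h_1+2h_2)=3s_2.$$
Every Teichm\"uller curve in $\HH(4)^{\rm odd}$ has $L=8/5$ \cite{CM1}, so $s_1=6/5$. Thus $s_2=2/5$ and $h_1+2h_2=1/5$. In particular $0\leq h_2\leq1/10$, which gives the bounds on $s_3$.
\end{proof}

The following example shows that Theorem~\ref{main} (2) does not extend to the fourth moment.

\begin{example}
There are three surfaces with three squares in $\HH(2)$, and they form one orbit. One has a single horizontal cylinder with $(w,h)=(3,1)$. Each of the other two has cylinders $(2,1)$ and $(1,1)$. Lemma~\ref{lem:cusp} gives
$$s_1=\frac{10}9,\qquad s_2=\frac59,\qquad s_3=\frac13,\qquad s_4=\frac{19}{81}.$$
The first three values agree with those of the stratum, whereas \eqref{eq:vor} gives $s_4(\HH(2))=18/81$.
\end{example}

By Lemma~\ref{lem:cont}, the bound of Theorem~\ref{main} (1) passes to every orbit closure in which Teichm\"uller curves are dense. We expect that this hypothesis is unnecessary.

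\begin{conjecture}
Every $\SL_2(\RR)$-invariant probability measure on $\HH(m_1,\ldots,m_n)$ satisfies $s_3\leq1/(2g-2+n)$.
\end{conjecture}

\end{document}
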